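# Stackelberg commitment is complete for the real polynomial hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of optimal commitment in normal-form games with several followers. When $k+2$ players commit to mixed strategies in turn, the problem is complete for $\Sigma_k\mathbb R$, the $k$-th level of the real polynomial hierarchy, for every fixed $k\ge1$. When one leader faces three or more followers who play the mixed Nash equilibrium worst for her, it is $\exists\forall\mathbb R$-complete. In both settings it is already this hard to tell whether the leader gets 0 or 1. Coniglio, Gatti and Marchesi conjectured that the second problem is $\Sigma_2^p$-complete; this holds only if $\exists\forall\mathbb R=\Sigma_2^p$. The main tool converts any sentence over the reals with a fixed number of alternations into a continuous min–max problem over cubes, without adding an alternation. This also proves a conjecture of Schaefer and Štefankovič and removes the compactness hypothesis from the real Toda theorem of Basu and Zell.

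## 1. Introduction

Games are given in normal form with rational payoffs written in binary. A mixed strategy of player $j$ is denoted $\sigma_j$, and $u_j$ is her expected payoff.

The class $\Sigma_k\mathbb R$ consists of the languages that reduce in polynomial time to deciding sentences $\exists x_1\forall x_2\cdots Q x_k\,\varphi$. Here the $x_j$ are real vectors and $\varphi$ is a Boolean combination of integer polynomial inequalities. The complementary class is $\Pi_k\mathbb R$. One writes $\exists\mathbb R=\Sigma_1\mathbb R$ and $\exists\forall\mathbb R=\Sigma_2\mathbb R$. We have $\Sigma_k^p\subseteq\Sigma_k\mathbb R$, and even $\exists\mathbb R$ is not known to lie in the Boolean polynomial hierarchy.

### The two problems

**Sequential commitment.** Players $1,\dots,p$ announce mixed strategies in this order, each seeing the earlier announcements. We use the usual optimistic convention of multilevel programming. Let $S_p(\sigma_{<p})$ be the set of best replies of player $p$. For $j<p$, let $S_j(\sigma_{<j})$ be the set of maximizers of $u_j$ among the continuations $(\sigma_j,\tau)$ with $\tau\in S_{j+1}(\sigma_{\le j})$. The problem $p$-COMMIT asks, given a rational $t$, whether $u_1(\sigma_1,\tau)\ge t$ for some $\sigma_1$ and some $\tau\in S_2(\sigma_1)$.

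**Pessimistic leadership.** The leader announces a mixed strategy $x$, and the followers then play simultaneously. Let $\pi(x)$ be the leader's least payoff over the mixed Nash equilibria of the followers' game. The *pessimistic value* is $P=\sup_x\pi(x)$.

### Previous results

With one follower, optimal commitment is solvable in polynomial time [8, 20].

Sequential commitment is NP-hard for three players (Conitzer and Sandholm [8]; see [16] for a recent variant). Hansen [12] proved that the minmax value of three-player games is $\exists\mathbb R$-complete, which implicitly gives $\exists\mathbb R$-hardness. I know of no stronger lower bound for any fixed number of players. By comparison, $(k+1)$-level *linear* programming is known to be $\Sigma_k^p$-complete (Jeroslow [13]; Sugishita and Carvalho [19]).

Pessimistic leadership is NP-hard and inapproximable (Basilico, Coniglio and Gatti [1]; see [10] for polymatrix games). For followers restricted to pure strategies, Coniglio, Gatti and Marchesi [7] proved NP-hardness with two followers and inapproximability with three. They left approximability with two followers open, and conjectured that the unrestricted problem is $\Sigma_2^p$-complete.

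### New results

For a rational tensor $T$ of order $p$, viewed as a multilinear form on a product of simplices, put
$$\operatorname{val}(T)=\max_{\sigma_1}\min_{\sigma_2}\max_{\sigma_3}\cdots\;T(\sigma_1,\dots,\sigma_p).$$
For $p=2$ this is the value of a matrix game.

**Theorem 1.** For every fixed $k\ge1$, deciding whether $\operatorname{val}(T)>0$ for tensors of order $k+2$ is $\Sigma_k\mathbb R$-complete. Hardness holds under the promise $\operatorname{val}(T)\ne0$.

**Theorem 2.** For every fixed $k\ge1$, the problem $(k+2)$-COMMIT is $\Sigma_k\mathbb R$-complete. In the hard instances, the first player's payoff is 1 on yes-instances and 0 on no-instances, in every subgame-perfect equilibrium. So the lower bound holds under every tie-breaking rule.

**Theorem 3.**

- **(a)** For every fixed number of followers, at least three, deciding $P\ge t$ is $\exists\forall\mathbb R$-complete.
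- **(b)** With two followers it is both $\exists\mathbb R$-hard and $\Sigma_2^p$-hard.
- **(c)** For polymatrix games with at least two followers, distinguishing $P\ge t$ from $P\le t-\delta$, with $t$ and $\delta>0$ given in binary, is a $\Sigma_2^p$-complete promise problem.
- **(d)** With two followers restricted to pure strategies, deciding $P\ge t$ is NP-hard.

All four lower bounds hold when the leader's payoffs lie in $\{0,1\}$ and $P$ is promised to be 0 or 1.

The gaps in Theorems 2 and 3 make the lower bounds apply to every multiplicative approximation, and to finding a strategy with any additive loss below 1. The gap in (d) answers the approximability question of [7]. The hardness half of the conjecture of [7] is true already for two followers. The membership half, for three or more followers, is equivalent to $\exists\forall\mathbb R=\Sigma_2^p$.

The obstacle to Theorems 1 and 2 is that games have compact strategy sets and continuous payoffs, while real sentences have unbounded quantifiers and exact equality tests. Schaefer and Štefankovič [17] define $\mathrm{bc}\text{-}\Sigma_k^<\mathbb R$ by restricting all variables to $[-1,1]$ and allowing only strict inequalities, without negation. They conjecture that it equals $\Sigma_k\mathbb R$ and call this "a striking open problem". It was known for $k\le2$ [14, 17].

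Write $\operatorname{opt}_j$ for $\max$ if the $j$-th quantifier is $\exists$, and for $\min$ otherwise.

**Theorem 4.** Fix $k\ge1$. Given a sentence $\Phi$ with $k$ alternating blocks, the last existential, one can compute in polynomial time rational polynomials $q_\nu$ of degree at most 2 such that
$$\operatorname{opt}_1\cdots\operatorname{opt}_k\ \min_\nu q_\nu(x_1,\dots,x_k),\qquad x_j\in[-1,1]^{n_j},$$
is positive if $\Phi$ is true and negative if $\Phi$ is false. Consequently $\Sigma_k\mathbb R=\mathrm{bc}\text{-}\Sigma_k^<\mathbb R$ for every $k$.

The method has a further consequence in the Blum–Shub–Smale (BSS) model. Basu and Zell [3] proved an analogue of Toda's theorem for a compact version of the hierarchy $\mathrm{PH}_{\mathbb R}$, with Betti numbers in the role of counting. They left the full hierarchy as an open problem.

**Theorem 5.** $\mathrm{PH}_{\mathbb R}\subseteq \mathrm P_{\mathbb R}^{\#\mathrm P_{\mathbb R}^\dagger}$.

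### The idea

Bounding the quantifiers by large radii does not work. The true sentence $\forall x\,\exists y\ x(xy-1)=0$ becomes false under any bound on $y$.

We instead fix polynomially many, widely separated scales. Each move consists of a point together with a window of scales inside the previous window. The polynomial relations satisfied by a point of $N$-space can change at no more than $N$ scales. So the player who wins the sentence can always choose a window in which they do not change, and there she has one move that is correct at every scale of the window.

Using a number of scales governed by the dimension is inspired by Gabrielov and Vorobjov [11]. Replacing infinitesimals by repeated squaring is a standard device [6, 15].

## 2. Results used

We use the following standard facts.

**(F1) Normal form** [6; 17, §2.1]. A sentence with $k$ alternating blocks, the last existential, can be converted in polynomial time to the form
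$$\Phi=Q_1x_1\cdots Q_kx_k\ [f(x_1,\dots,x_k)=0],\qquad x_j\in\mathbb R^n,\tag{1}$$
where $f$ is an explicitly given nonnegative integer polynomial of degree at most 4. In the BSS model, every language in $\mathrm{PH}_{\mathbb R}$, or its complement, reduces to such sentences with real coefficients, for some fixed $k$ [5, §21.4].

**(F2) Model completeness.** An embedding of real closed fields preserves the truth of all first-order formulas.

**(F3) Effective quantifier elimination** [2, Theorem 14.16]. For each $k$ there is a constant $c$ with the following property. A prenex formula of size $s$ with $k$ blocks and explicitly given integer polynomials of bounded degree is equivalent, over every real closed field, to a quantifier-free formula whose integer polynomials have degrees and coefficient bit sizes at most $2^{s^c}$.

**(F4) Linear sentences** [18]. Deciding $\exists\forall$ sentences over $\mathbb R$ whose atoms are rational linear inequalities is in $\Sigma_2^p$.

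## 3. Making the quantifiers compact

Fix $\Phi$ as in (1) and put $N=kn$. In §§3.1–3.2 the coefficients of $f$ may be arbitrary reals.

### 3.1 Scales

Let $M\ge1$. Put $K_0=\mathbb R$, and for $1\le i\le M$ let $K_i$ be the real closed field of Puiseux series in a positive infinitesimal $\varepsilon_i$ over $K_{i-1}$. Then $R_i=1/\varepsilon_i$ exceeds every element of $K_{i-1}$. Define rings
$$O_i=\{z\in K_M:\ |z|\le c\text{ for some }c\in K_i\},\qquad O_0\subseteq O_1\subseteq\dots\subseteq O_M.$$

Each $z\in O_i$ has a unique *standard part* $\mathrm{st}_i z\in K_i$ such that $|z-\mathrm{st}_i z|$ is smaller than every positive element of $K_i$. It is obtained by taking constant terms successively in $\varepsilon_M,\dots,\varepsilon_{i+1}$. The map $\mathrm{st}_i:O_i\to K_i$ is a ring homomorphism fixing $K_i$. For $i\le j$ we have $\mathrm{st}_j(O_i)\subseteq O_i$, and $\mathrm{st}_i\,\mathrm{st}_j=\mathrm{st}_i$ on $O_i$. We apply these maps to vectors coordinatewise.

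Let $x\in O_a^m$ with $m\le N$. Call an index $i$ with $a<i\le M$ *critical for $x$* if some polynomial in $\mathbb R[X_1,\dots,X_m]$ vanishes at $\mathrm{st}_{i-1}x$ but not at $\mathrm{st}_ix$.

**Lemma 6.**

1. At most $N$ indices are critical for $x$.
2. Suppose $a\le c<b\le M$ and none of $c+1,\dots,b$ is critical. Let $W$ be a first-order formula with real parameters such that $K_b\models\exists y\,W(\mathrm{st}_bx,y)$. Then there is a vector $y$ with coordinates in $O_c$ such that
$$K_i\models W(\mathrm{st}_ix,\mathrm{st}_iy)\qquad\text{for all }c\le i\le b.$$

*Proof.* (1) For $i\ge a$, the ideal $\mathfrak p_i=\{g\in\mathbb R[X]:g(\mathrm{st}_ix)=0\}$ is prime. For $i>a$ we have $g(\mathrm{st}_{i-1}x)=\mathrm{st}_{i-1}\,g(\mathrm{st}_ix)$, so $\mathfrak p_{i-1}\supseteq\mathfrak p_i$. The inclusion is strict exactly when $i$ is critical. Since $\mathbb R[X]$ has Krull dimension $m\le N$, at most $N$ inclusions are strict.

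(2) Put $z=\mathrm{st}_bx\in O_c^m$, so that $\mathbb R[z]\subseteq O_c$. By hypothesis $\mathfrak p_c=\mathfrak p_b$. Hence, if $g\in\mathbb R[X]$ and $g(z)\neq0$, then $\mathrm{st}_c\,g(z)=g(\mathrm{st}_cx)\ne0$, and therefore $1/g(z)\in O_c$. So the field $\mathbb R(z)$ is contained in $O_c$.

Let $L$ be the field of elements of $K_b$ algebraic over $\mathbb R(z)$. It is real closed. A root of a monic polynomial is bounded by one plus the sum of the absolute values of its coefficients, so $L\subseteq O_c$.

By (F2) there is a vector $y$ over $L$ with $L\models W(z,y)$. For $c\le i\le b$, the map $\mathrm{st}_i$ restricts to a homomorphism of fields $L\to K_i$, hence to an embedding. This embedding fixes $\mathbb R$ and sends $z$ to $\mathrm{st}_ix$. A second use of (F2) gives $K_i\models W(\mathrm{st}_ix,\mathrm{st}_iy)$. ∎

### 3.2 The window game

Put $h_k=2$, $h_{j-1}=1+(N+1)h_j$, and $M=h_0-1$. We build a tree of depth $k$ whose nodes at depth $j$ are intervals of $h_j$ consecutive integers. The root is $I_0=\{0,\dots,M\}$. The children of a node are obtained by deleting its least element and cutting the rest into $N+1$ intervals of equal length. For fixed $k$, both $M$ and the size of the tree are $O((N+1)^k)$.

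Given positive radii $\rho_1,\dots,\rho_M$ in a real closed extension of $\mathbb R$, the *window game* has $k$ rounds. In round $j$, player $Q_j$ chooses a child $I_j$ of $I_{j-1}$ and a vector $x_j$ with $\|x_j\|_\infty\le\rho_{\min I_j}$. The final score is
$$1-\rho_{\max I_k}\,f(x_1,\dots,x_k).$$

**Proposition 7.** Play the window game over $K_M$ with $\rho_i=R_i$. If $\Phi$ is true, player $\exists$ can force a positive score. If $\Phi$ is false, player $\forall$ can force a negative score.

*Proof.* Call $\exists$ the winner if $\Phi$ is true, and $\forall$ the winner otherwise. Let $W_j(x_1,\dots,x_j)$ be the formula $Q_{j+1}x_{j+1}\cdots Q_kx_k\,[f=0]$ in the first case, and its negation in the second. Then $W_{j-1}$ is equivalent to $\exists x_jW_j$ in the winner's rounds, and to $\forall x_jW_j$ in the other rounds.

The winner maintains the following invariant after round $j$:

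> The vector $x=(x_1,\dots,x_j)$ has coordinates in $O_{\min I_j}$, and $K_i\models W_j(\mathrm{st}_ix)$ for every $i\in I_j$.

For $j=0$ this holds by (F2).

Suppose the opponent moves in round $j$. The bound on $x_j$ puts its coordinates in $O_{\min I_j}$. Since $I_j\subseteq I_{j-1}$ and $W_{j-1}\equiv\forall x_jW_j$, the invariant persists.

Suppose the winner moves in round $j$. Apply Lemma 6 to $(x_1,\dots,x_{j-1})$ with $a=\min I_{j-1}$. By part 1, one of the $N+1$ children of $I_{j-1}$ contains no critical index. She chooses this child, say $I_j=\{c+1,\dots,b\}$. She plays the vector $y$ given by part 2 for $W=W_j$. Its coordinates lie in $O_c$, so $\|y\|_\infty<R_{c+1}$ and the move is legal. Part 2 gives the invariant.

At the end, $I_k=\{b-1,b\}$ for some $b$. If $\Phi$ is true, then $f(\mathrm{st}_bx)=0$. The image of the score under $\mathrm{st}_b$ is then 1, so the score is positive.

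If $\Phi$ is false, then $\gamma=f(\mathrm{st}_{b-1}x)\in K_{b-1}$ is nonzero. It is positive because $f\ge0$. Thus $f(x)>\gamma/2>1/R_b$, and the score is negative. ∎

We now express the window game with exactly $k$ quantifier blocks. Give each non-root node $I$ its own variable vector $y_I\in[-1,1]^n$, and let $Y_j$ collect the vectors at depth $j$. To the leaf reached along $I_1,\dots,I_k$, attach the polynomial
$$1-\rho_{\max I_k}\,f(\rho_{\min I_1}y_{I_1},\dots,\rho_{\min I_k}y_{I_k}).\tag{2}$$
To a node of depth $j-1$, attach $\operatorname{opt}_j$ of the functions at its children. Let $G(Y,\rho)$ be the function at the root.

For $\bowtie\,\in\{>,\ge\}$, consider the statement that player $\exists$ can force a score $\bowtie0$. It is built from quantifiers over the $y_I$ and from finite conjunctions and disjunctions over children. Each $y_I$ occurs only in its own branch. We may therefore pull out all quantifiers of depth 1, then all of depth 2, and so on. This gives the equivalent formula
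$$\Theta_{\bowtie}(\rho):\qquad Q_1Y_1\cdots Q_kY_k\ [G(Y,\rho)\bowtie0],$$
where all variables range over $[-1,1]$. It has polynomial size, and its atoms have degree at most 9. Proposition 7 says:
$$\Phi\text{ true}\ \Rightarrow\ K_M\models\Theta_>(R),\qquad \Phi\text{ false}\ \Rightarrow\ K_M\models\neg\Theta_\ge(R).\tag{3}$$

### 3.3 Real radii

Now assume $f$ has integer coefficients. By (F3), both $\Theta_>$ and $\Theta_\ge$ are Boolean combinations of sign conditions on polynomials in $\mathbb Z[\rho]$ with degrees and bit sizes at most $D$. Here $\log D$ is polynomial in the input size. We need only this bound and never compute the polynomials.

Let $E$ be the least power of two exceeding $(M+1)D$, and put $r_i=2^{E^i}$.

Every nonzero polynomial $g$ obeying these bounds has the same sign at $r$ as at $R$. To see this, order exponent vectors $\alpha$ lexicographically, with $\alpha_M$ most significant. The sign of $g(R)$ is the sign of the leading coefficient. The weights $w(\alpha)=\sum_{i=1}^M\alpha_iE^i$ are distinct multiples of $E$ and are ordered in the same way. If $w$ is the leading weight, the leading term of $g(r)$ has absolute value at least $2^w$. The other terms together have absolute value at most
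$$(D+1)^M\,2^D\,2^{w-E}<2^w.$$
Therefore (3) holds over $\mathbb R$ with $r$ in place of $R$.

By a *circuit* we mean a straight-line program with rational constants and gates $+$, $\times$ and $|\cdot|$. It is *bounded* on a domain if all its inputs and gate values lie in $[-1,1]$ there. Bounded circuits can compute maxima and minima, because these equal $(a/2+b/2)\pm|a/2-b/2|$.

**Proposition 8.** From $\Phi$ one can compute in polynomial time a circuit $F(Y_1,\dots,Y_k)$, bounded on the product of the cubes, such that $\operatorname{opt}_1\cdots\operatorname{opt}_kF$ is positive if $\Phi$ is true and negative if $\Phi$ is false.

*Proof.* Let $C$ be one plus the sum of the absolute values of the coefficients of $f$. Put $\rho=r$ and divide each leaf polynomial (2) by the positive number $C\,r_{\max I_k}\prod_j r_{\min I_j}^4$. This does not change the sign of any function in the tree.

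Each leaf is now a polynomial of bounded degree in $Y$ and the numbers $1/r_i$, and the absolute values of its coefficients sum to at most 1. The number $1/r_i$ is obtained from $1/2$ by $i\log_2E$ squarings. So the new root function $F$ has a bounded circuit of polynomial size.

Since $F$ is continuous and the cubes are compact, all extrema are attained. Thus $\Theta_>(r)$ says that the value is positive, and $\neg\Theta_\ge(r)$ says that it is negative. ∎

### 3.4 From circuits to quadratics

**Lemma 9.** Given a circuit $F$ bounded on $\Omega$, one can compute in polynomial time rational polynomials $q_\nu$ of degree at most 2 such that
$$F(x)=\max_{\zeta\in[-1,1]^e}\ \min_\nu q_\nu(x,\zeta)\qquad\text{for all }x\in\Omega.$$

*Proof.* Number the gates $1,\dots,s$, the last being the output. Let $\zeta$ consist of two variables $z_t,\lambda_t$ for each gate $t$. Write $a,b$ for the arguments of gate $t$, which are inputs or earlier $z$-variables. Form a list of *tests* containing the zero polynomial and:

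- $\pm(z_t-c)$ for a constant gate $c$;
- $\pm(z_t-a-b)$ for a sum gate;
- $\pm(z_t-ab)$ for a product gate;
- $a-z_t$, $-a-z_t$ and $z_t-\lambda_ta$ for an absolute-value gate.

Let $\eta\ge0$ be the maximum of the tests. Each $z_t$ is within $\eta$ of the result of applying its gate to its arguments. Every gate operation is 2-Lipschitz on $[-1,1]^2$ in the maximum norm. By induction, $z_t$ is within $(2^t-1)\eta$ of the true value of gate $t$.

Let the $q_\nu$ be the polynomials $z_s-2^s\cdot(\text{test})$. Then $\min_\nu q_\nu=z_s-2^s\eta\le F(x)$. Equality holds when the $z_t$ are the true gate values and $\lambda_t=\operatorname{sign}a$ at the absolute-value gates. ∎

*Proof of Theorem 4.* Apply (F1), Proposition 8 and Lemma 9, and merge $\zeta$ into the last block, which is a maximum. This proves the first assertion.

For odd $k$, a $\Sigma_k$ sentence is therefore equivalent to $\exists x_1\cdots\exists x_k\bigwedge_\nu q_\nu>0$, with alternating quantifiers over cubes. For even $k$, apply the construction to the negated sentence. The original sentence is then equivalent to $\exists x_1\cdots\forall x_k\bigvee_\nu q_\nu<0$ over cubes. Clearing denominators gives $\Sigma_k\mathbb R\subseteq\mathrm{bc}\text{-}\Sigma_k^<\mathbb R$. The reverse inclusion is immediate. ∎

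## 4. Multilinear games: proof of Theorem 1

**Membership.** By von Neumann's minimax theorem, the optimizations over $\sigma_{k+1}$ and $\sigma_{k+2}$ may be exchanged. Those over $\sigma_k$ and $\sigma_{k+2}$ are then adjacent and of the same kind, so they form one block. The innermost optimization, over $\sigma_{k+1}$, is attained at a pure action and becomes a finite conjunction or disjunction. All extrema are attained, so $\operatorname{val}(T)>0$ is a $\Sigma_k$ sentence.

**Hardness.** Let $\Phi$ be as in (1), with $Q_k=\exists$, and take $F$ from Proposition 8.

*Players $1,\dots,k-1$.* Let $d_j$ be the dimension of $Y_j$. Give player $j<k$ the actions $(i,\pm)$ for $1\le i\le d_j$. Decode her strategy by
$$Y_{j,i}=d_j\cdot\max\Bigl(-\tfrac1{d_j},\ \min\bigl(\tfrac1{d_j},\ \sigma_j(i,+)-\sigma_j(i,-)\bigr)\Bigr).$$
This maps the simplex onto the cube: the strategy $\sigma_j(i,\pm)=(1\pm Y_{j,i})/(2d_j)$ decodes to $Y_j$. The map has a bounded circuit, with multiplication by $d_j$ done by repeated addition.

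Compose these maps with $F$ and apply Lemma 9. Write $\sigma=(\sigma_1,\dots,\sigma_{k-1})$ and $w=(Y_k,\zeta)$. The value in Proposition 8 equals $\operatorname{opt}_1\cdots\operatorname{opt}_{k-1}\Psi(\sigma)$, where
$$\Psi(\sigma)=\max_{\|w\|_\infty\le1}\ \min_\nu q_\nu(\sigma,w).$$

*The last three players.* Write $\xi=(\sigma,w)\in\mathbb R^d$. Choose polynomials $b_\nu(\xi,v)$, affine in $\xi$ and affine in $v\in\mathbb R^d$, with $b_\nu(\xi,\xi)=q_\nu(\xi)$. Let $\Lambda$ be a common Lipschitz constant for them on $[-d,d]^{2d}$ in the maximum norm. We may take $2d$ times the sum of the absolute values of all their coefficients.

- Player $k$ has as actions the vectors $\pm d\,e_i$ in the space of $w$. We let $w$ be the mean of her mixed strategy.
- Player $k+2$ has as actions the vectors $\pm d\,e_i$ in $\mathbb R^d$. We let $v$ be the mean of her mixed strategy.
- Player $k+1$ has as actions the pairs $(\nu,c)$, where $c$ is one of the affine functions $0$, $\pm(\xi_i-v_i)$ and $\pm w_i-1$.

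Thus $w$ and $v$ range over $\ell_1$-balls of radius $d$, which contain the unit cubes. When player $k+1$ plays $(\nu,c)$, set
$$T=b_\nu(\xi,v)-2\Lambda\,c(\xi,v).$$
This is affine in each player's strategy separately, so it is the expectation of its values at pure profiles. These values form a tensor of polynomial size.

We claim that for every $\sigma$,
$$\max_{\sigma_k}\min_{\sigma_{k+1}}\max_{\sigma_{k+2}}T=\Psi(\sigma).\tag{4}$$
By the minimax theorem, the left side equals
$$\max_{w,v}\ \bigl[\min_\nu b_\nu(\xi,v)-2\Lambda\eta\bigr],\qquad\text{where }\eta=\max_c c(\xi,v)\ge0.$$
Taking $w$ in the unit cube and $v=\xi$ gives $\eta=0$. So the left side is at least $\Psi(\sigma)$.

Conversely, given $w$ and $v$, clip each coordinate of $w$ to $[-1,1]$ to obtain $w'$, and put $\xi'=(\sigma,w')$. Then $\|\xi-\xi'\|_\infty\le\eta$ and $\|v-\xi'\|_\infty\le2\eta$. Hence $b_\nu(\xi,v)-2\Lambda\eta\le q_\nu(\xi')$ for every $\nu$. This proves (4).

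So the alternating value of $T$, starting with $\operatorname{opt}_1$, is positive if $\Phi$ is true and negative otherwise. For odd $k$ this is the required reduction. For even $k$, let $\Phi$ be the negation of the given $\Sigma_k$ sentence and output $-T$. ∎

## 5. Sequential commitment: proof of Theorem 2

**Hardness.** Take $T$ from Theorem 1, with $\operatorname{val}(T)\ne0$. Put $\mu(\sigma_1)=\min_{\sigma_2}\max_{\sigma_3}\cdots T$, so that $\operatorname{val}(T)=\max\mu$.

Give player 2 a new action $\bot$, and extend $T$ by zero on the profiles that use it. For $j\ge2$, let $u_j=(-1)^{j+1}T$. Player 1 receives 1 if player 2 plays $\bot$, and 0 otherwise.

Every player after the first maximizes or minimizes the same continuous function. By backward induction, optimal continuations exist after every nonempty history, and all of them give $T$ its alternating min–max value. This holds both for the sets $S_j$ and for subgame-perfect equilibria.

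If player 2 commits to $(1-\lambda)\bot+\lambda\sigma_2$, where $\sigma_2$ avoids $\bot$, the continuation value is $\lambda$ times the value after $\sigma_2$. Player 2 minimizes this value. So she must choose $\lambda=0$ if $\mu(\sigma_1)>0$, and $\lambda=1$ if $\mu(\sigma_1)<0$.

If $\operatorname{val}(T)>0$, player 1 can therefore secure 1. If $\operatorname{val}(T)<0$, she gets 0 whatever she does.

**Membership.** Let $p=k+2$, and let $A_j(\sigma)$ be the statement $\sigma_{\ge j}\in S_j(\sigma_{<j})$. The statement $A_p$ is quantifier-free. For $j<p$,
$$A_j(\sigma)\iff A_{j+1}(\sigma)\ \wedge\ \forall\tau\,\bigl[A_{j+1}(\sigma_{<j},\tau)\Rightarrow u_j(\sigma_{<j},\tau)\le u_j(\sigma)\bigr].\tag{5}$$
In particular, $A_{p-1}$ has a $\Pi_1$ definition.

It also has a $\Sigma_1$ definition. Indeed, $A_{p-1}(\sigma)$ says that $A_p(\sigma)$ holds and that, for each pure action $a$ of player $p$, no mixed strategy $\sigma'$ of player $p-1$ satisfies
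$$a\text{ is a best reply to }(\sigma_{<p-1},\sigma'),\qquad u_{p-1}(\sigma_{<p-1},\sigma',a)>u_{p-1}(\sigma).$$
This system is linear in $\sigma'$. By Motzkin's transposition theorem, its unsolvability is an existential statement about multipliers.

Using both definitions in (5) shows that $A_{p-2}$ is $\Pi_1$. Each further use of (5) adds one block and multiplies the size by a constant. So $A_2$ is $\Sigma_1$ for $k=1$ and $\Pi_{k-1}$ for $k\ge2$. In both cases $\exists\sigma\,[A_2(\sigma)\wedge u_1(\sigma)\ge t]$ is a $\Sigma_k$ sentence of polynomial size. ∎

## 6. Pessimistic leadership: proof of Theorem 3

Let $\mathrm{NE}(x,y)$ be the quantifier-free formula saying that $y$ is a Nash equilibrium of the followers' game induced by $x$. Write $u(x,y)$ for the leader's payoff.

### Membership in (a)

Consider the formula
$$\Theta(\rho):\qquad\exists x\,\forall y\ \bigl[\mathrm{NE}(x,y)\Rightarrow\rho\,(t-u(x,y))<1\bigr],$$
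with $x$ ranging over the leader's simplex. If $P\ge t$, it holds for all $\rho>0$. If $P<t$, it fails for all large $\rho$.

By (F3) and Cauchy's root bound, its truth value is constant for $\rho\ge2^{2^s}$, where $s$ is polynomial in the input size. The number $2^{2^s}$ can be defined by $s$ squarings, using extra existential variables. So the problem is in $\exists\forall\mathbb R$.

### Hardness in (a), and $\exists\mathbb R$-hardness in (b)

Take a tensor of order 4 from Theorem 1. By the minimax theorem, $\operatorname{val}(T)=\max_x\mu(x)$, where
$$\mu(x)=\min_{\sigma_2,\sigma_4}\ \max_{\sigma_3}\ T(x,\sigma_2,\sigma_3,\sigma_4).$$
We add an outside option, in the spirit of [12]. Player 1 is the leader. Give player 3 a new action $\bot$ and extend $T$ by zero there. Player 3 receives $T$, and players 2 and 4 receive $-T$. The leader receives 0 if player 3 plays $\bot$, and 1 otherwise.

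If $\mu(x)\le0$, a minimizing pair $(\sigma_2,\sigma_4)$ together with $\bot$ is an equilibrium. Player 3 has no profitable deviation, and players 2 and 4 receive 0 whatever they do. So $\pi(x)=0$.

If $\mu(x)>0$, then $\bot$ is never a best reply, so $\pi(x)=1$.

Hence $P=1$ if $\operatorname{val}(T)>0$, and $P=0$ otherwise. Further followers can be added with one action each. The same construction for a tensor of order 3, without player 4, proves $\exists\mathbb R$-hardness with two followers.

### $\Sigma_2^p$-hardness in (b) and (c)

We adapt the literal–clause game of Conitzer and Sandholm [9]. It is $\Sigma_2^p$-hard to decide $\exists a\,\forall b\,\neg\psi(a,b)$, where $a,b$ are Boolean vectors and $\psi$ is in conjunctive normal form. Let $\psi$ have $m$ variables. Add to it the clause $v\vee\neg v$ for every variable $v$.

The leader's actions are the literals of the $a$-variables. The two followers have the same actions. When the leader plays $x$ and the other follower plays $y$, a follower's payoffs are:

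| Action | Payoff |
|---|---|
| a literal $\ell$ of any variable | $-y(\neg\ell)$ |
| a clause $C$ | $1-m\sum_{\ell\in C}y(\ell)$ |
| $t_\ell$, for a literal $\ell$ of an $a$-variable | $x(\ell)-x(\neg\ell)-m\,y(\ell)$ |
| $\bot$ | $1-\sum_{\text{literals }\ell}y(\ell)$ |

The leader receives 0 if the first follower plays a literal, and 1 otherwise. Every payoff is a sum of two-player terms, so this is a polymatrix game.

Let $\alpha(x)$ be the partial assignment $\{\ell:x(\ell)>x(\neg\ell)\}$. Suppose it extends to an assignment satisfying $\psi$. Let both followers play uniformly on the $m$ true literals. Those literals pay 0 and all other actions pay at most 0. This is an equilibrium, so $\pi(x)=0$.

Conversely, let $(y,y')$ be an equilibrium in which the first follower plays a literal with positive probability. Literals pay at most 0, so all his actions pay at most 0. The row for $\bot$ shows that $y'$ is supported on literals. By the same reasoning, all actions of the second follower pay at most 0 and $y$ is supported on literals.

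Now $\bot$ pays exactly 0 to both followers, so both equilibrium payoffs are 0. Thus no literal in the support of $y$ has its negation in the support of $y'$. The clauses $v\vee\neg v$ give every variable mass at least $1/m$, hence exactly $1/m$, under both strategies. So $y=y'$ is uniform on the true literals of one assignment. The clause rows show that this assignment satisfies $\psi$, and the rows $t_\ell$ show that it extends $\alpha(x)$.

Therefore $\pi(x)=1$ if $\alpha(x)$ has no satisfying extension, and $\pi(x)=0$ otherwise. Every full assignment to $a$ arises as some $\alpha(x)$. Also, if a partial assignment has no satisfying extension, neither does any completion of it on $a$. So $P=1$ if $\exists a\forall b\,\neg\psi$ holds, and $P=0$ otherwise.

### Membership in (c)

In a polymatrix game, the payoff of each pure action is affine in the other players' strategies jointly. So $\mathrm{NE}(x,y)$ is a Boolean combination of linear inequalities.

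Compute a rational $\eta>0$ such that changing $x$ by at most $\eta$ in the maximum norm changes $u(x,y)$ by at most $\delta/4$. Guess a rational vector $\tilde x$ with polynomially many bits, and test the sentence
$$\exists x\,\forall y\ \Bigl[\|x-\tilde x\|_\infty\le\eta\ \wedge\ \bigl(\mathrm{NE}(x,y)\Rightarrow u(\tilde x,y)\ge t-\delta/2\bigr)\Bigr],$$
with $x$ in the leader's simplex. The sentence is linear, so by (F4) the whole procedure is in $\Sigma_2^p$.

If $P\ge t$, some $x$ has $\pi(x)\ge t-\delta/4$, and a rounding of $x$ is accepted. If some guess is accepted, then $P\ge t-3\delta/4>t-\delta$.

### Part (d)

Take a 3-CNF formula. The leader's actions are the literals. The first follower chooses a clause and always receives 0. The second follower chooses either $\bot$, which pays 0, or a position $i\in\{1,2,3\}$. Position $i$ pays $x(\ell)-x(\neg\ell)$, where $\ell$ is the $i$-th literal of the chosen clause. The leader receives 0 at $\bot$ and 1 otherwise.

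The pure equilibria are exactly the pairs consisting of a clause and a best reply to it. So the leader's worst payoff is 1 if every clause contains a literal with $x(\ell)>x(\neg\ell)$, and 0 otherwise. Such an $x$ exists exactly when the formula is satisfiable. ∎

## 7. The real Toda theorem: proof of Theorem 5

A function in $\#\mathrm P_{\mathbb R}^\dagger$ takes a real input $w$ and returns the Betti numbers, in singular homology, of a set $S_w$. Here the relation $z\in S_w$ must be decidable in polynomial time by a BSS machine. The sets need not be compact.

We use the following theorem of Basu and Zell [3]. For fixed $k$, sentences with $k$ quantifier blocks ranging over spheres, whose quantifier-free part defines a closed set, can be decided in polynomial time with a $\#\mathrm P_{\mathbb R}^\dagger$ oracle.

With real inputs, no explicit radii are large enough. The next lemma lets the oracle pass to the limit instead.

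**Lemma 10.** Let $Z_t\subseteq\mathbb R^m$, for $0<t<1$, be a semialgebraic family with a polynomial-time membership test. The Betti numbers of $Z_t$ for all sufficiently small $t$ can be found with one oracle call.

*Proof.* After applying the homeomorphism $z\mapsto z/(1+\|z\|_\infty)$, we may assume $Z_t\subseteq(-1,1)^m$. Put
$$X=\{(t,tz):0<t<1,\ z\in Z_t\},\qquad X^+=X\cup\{0\}.$$
By Hardt's triviality theorem [2, §9.3], there are $t_0>0$, a set $Z$, and a homeomorphism from $(0,t_0)\times Z$ to $X\cap\{t<t_0\}$ that preserves $t$. In particular, $Z_t\cong Z$ for $t<t_0$.

Shrinking $t$ to 0 in these coordinates contracts $X^+\cap\{t<t_0\}$ to the origin. The contraction is continuous because the maximum norm of a point of $X^+$ equals its $t$-coordinate. Excising $\{t\ge t_0\}$ gives, with rational coefficients,
$$H_{i+1}(X^+,X)\cong\tilde H_i(Z)\qquad(i\ge-1).$$
As usual, $\tilde H_{-1}(Z)$ is nonzero exactly when $Z$ is empty.

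Now define
$$Y=(X^+\times\{0\})\ \cup\ \{((1-s)v,s):v\in X,\ 0<s<1\}\ \cup\ \{(0,1)\}.$$
Membership in $Y$ is decidable in polynomial time. Cover $Y$ by the relatively open sets $A=Y\cap\{s<1\}$ and $B=Y\cap\{s>0\}$. The set $B$ is star-shaped about $(0,1)$. The map $(v',s)\mapsto v'/(1-s)$ gives homotopy equivalences $A\to X^+$ and $A\cap B\to X$. By excision and the five lemma,
$$\tilde H_*(Y)\cong H_*(Y,B)\cong H_*(A,A\cap B)\cong H_*(X^+,X).$$
So the Betti numbers of $Y$ determine those of $Z$. ∎

*Proof of Theorem 5.* By (F1), it suffices to decide sentences (1) in which $f$ has a real coefficient vector $c$. Apply (F3) to $\Theta_\ge$, with both $c$ and $\rho$ as free variables, and define $E$ as in §3.3.

Fix $c$ and substitute $\rho_i=t^{-E^i}$. For all sufficiently small $t>0$, each resulting polynomial has the same sign as at $\rho=R$. That sign is the sign of its lexicographically leading coefficient, or zero if all its coefficients vanish. By (3), $\Phi$ is therefore equivalent to
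$$\Theta_\ge(t^{-E},\dots,t^{-E^M})\tag{6}$$
for all sufficiently small $t$.

Sentence (6) can be put in the form required by Basu and Zell. If $Y_j$ has dimension $d$, write it as $d$ times the first $d$ coordinates of a point of the sphere $S^d$. For an existential block, conjoin the condition $Y_j\in[-1,1]^d$. For a universal block, disjoin the condition $Y_j\notin(-1,1)^d$. The latter is valid because the rest of the formula defines a closed condition, which holds on the closed cube if it holds on the open cube. The resulting quantifier-free part defines a closed set.

Hence a polynomial-time oracle machine decides (6) on input $(c,t)$, computing the powers of $t$ by repeated squaring. We simulate this machine for all sufficiently small $t$ at once.

Each register holds a rational function of $t$, stored as a pair of straight-line programs of polynomial size. An oracle query is answered by Lemma 10, taking $Z_t$ to be the queried set, or the empty set if a denominator vanishes at $t$. A branch on $g(t)\ge0$ is also answered by Lemma 10, taking $Z_t$ to be a point if $g(t)$ is defined and nonnegative, and empty otherwise. The membership tests for these sets are uniform in $c$ and the stored programs, so a single $\#\mathrm P_{\mathbb R}^\dagger$ oracle suffices.

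By induction on the number of steps, the simulation follows the machine's computation for all sufficiently small $t$. It therefore decides $\Phi$ in polynomial time. ∎

## 8. What remains open

For exactly two simultaneous followers in a general normal-form game, Theorem 3 gives $\Sigma_2^p$-hardness and $\exists\mathbb R$-hardness, and its proof gives membership in $\exists\forall\mathbb R$. The exact class is not determined. All our lower bounds concern players who respond exactly optimally. It would also be interesting to know whether Theorem 1 can settle the existence problem for multi-player evolutionarily stable strategies, which Blanc and Hansen [4] placed in $\exists\forall\mathbb R$.
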